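\documentclass[11pt,a4paper]{article}

\usepackage{amsmath,amssymb}

\newtheorem{dfn}{Definition}[section]
\newtheorem{thm}[dfn]{Theorem}
\newtheorem{rmk}[dfn]{Remark}
\newtheorem{lem}[dfn]{Lemma}
\newtheorem{cor}[dfn]{Corollary}

\newcommand{\p}{\partial}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\vac}{\mathbf{1}}
\newcommand{\wt}{\operatorname{wt}}

\newenvironment{prf}{\noindent \textit{Proof} \ }{\hfill $\Box$}
\newenvironment{prfn}[1]{\vskip 1em \noindent \textit{Proof of #1} \ }{\hfill $\Box$}

\begin{document}
\title{Characterization Theorem of $C_2$-Cofiniteness for Vertex Operator Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In \cite{ABD}, Abe, Buhl and Dong showed that a $C_2$-cofinite vertex operator algebra of CFT type has only finitely many irreducible weak modules. We prove the converse, without assuming finite generation, simplicity or unitarity. More precisely, if the algebra is not $C_2$-cofinite, then all but countably many complex numbers occur as weights of its irreducible weak modules. Under an integrality condition, every complex number occurs.
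\end{abstract}

\section{Introduction}

In his work on the modular invariance of characters \cite{Zh}, Zhu introduced the following condition on a vertex operator algebra $V$:
\begin{equation}
\dim V/C_2(V)<\infty,\qquad C_2(V)=\mathrm{Span}_\C\{a_{(-2)}b\mid a,b\in V\}. \label{c2}
\end{equation}
It is called $C_2$-cofiniteness, and it is a hypothesis of most general theorems on the representations of $V$. Its definition does not mention modules, but it implies that there are only finitely many irreducible ones. The question whether this implication can be reversed has two versions, according to the modules that are counted:
\begin{itemize}
\item Is $V$ $C_2$-cofinite if it has finitely many irreducible \emph{admissible} modules, i.e.\ modules graded by the nonnegative integers?
\item Is $V$ $C_2$-cofinite if it has finitely many irreducible \emph{weak} modules, i.e.\ modules on which no grading is imposed?
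\end{itemize}
A positive answer to the first version would imply Zhu's conjecture that rational vertex operator algebras are $C_2$-cofinite. The second version asks for the converse of the finiteness theorem of Abe, Buhl and Dong \cite{ABD}.

The known ways of deriving \eqref{c2} from representation theory are of two kinds.
\begin{enumerate}
\item One imposes a condition on a whole category of weak modules, reducible ones included. Dong, Li and Mason \cite{DLM1} call $V$ regular if every weak module is a direct sum of irreducible ordinary modules, and Li \cite{Li} proved that such an algebra is $C_2$-cofinite. Miyamoto \cite{Mi} showed that \eqref{c2} holds if and only if every weak module is a sum of generalized eigenspaces of $L_0$. Dong and Yu \cite{DY} deduced it from the complete reducibility of all $\Z$-graded weak modules.

\item One uses only admissible modules, and restricts the algebra. Dong, Gao, Ren and Zhu \cite{DGRZ} recently proved that a simple, finitely strongly generated $V$ of CFT type is $C_2$-cofinite if its Zhu algebra is finite dimensional. Dong, Ren, Xu and Zhu \cite{DRXZ} reached the same conclusion for simple unitary $V$. For finitely strongly generated $V$, the failure of \eqref{c2} produces a point of the associated variety other than the origin, and the proof in \cite{DGRZ} is a study of such points. In general this tool is not available, because an infinitely generated graded algebra can consist of nilpotent elements in all positive degrees.
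\end{enumerate}

Here we answer the second version of the question for every vertex operator algebra of CFT type. We show that the number of irreducible weak modules is finite if \eqref{c2} holds, and is at least the cardinality of the continuum if it fails. In the latter case the weights of these modules cover $\C$ up to a countable set. Hence the rationality of weights, a known consequence of \eqref{c2}, is also equivalent to it. For a class of algebras which includes all subquotients of lattice, affine and Virasoro vertex operator algebras, the exceptional set is empty. We do not settle the first version or Zhu's conjecture. What we obtain for that conjecture is a reduction to a statement about irreducible modules, see Corollary \ref{cor-rational}.

The method can be seen on the Heisenberg algebra of rank one. Its Fock space is $\C[x_1,x_2,\dots]$, with
\[\alpha_{-n}=x_n,\quad \alpha_n=n\frac{\p}{\p x_n}\quad (n\ge1),\qquad \alpha_0=0,\qquad L_0=\sum_{n\ge1}n\,x_n\frac{\p}{\p x_n}.\]
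The vectors $x_1^N$ satisfy
\begin{equation}
L_0\,x_1^N=N\,x_1^N,\qquad \alpha_n\,x_1^N=0\quad (n\ge2). \label{heis}
\end{equation}
If the exponent $N$ is replaced by $\lambda\in\C\setminus\Z$, the same formulas define an irreducible weak module
\[x_1^\lambda\,\C[x_1,x_1^{-1},x_2,x_3,\dots],\]
whose set of weights is $\lambda+\Z$.

Two features of \eqref{heis} make this interpolation possible: the weight takes infinitely many values, and the range of annihilating modes does not depend on $N$. When \eqref{c2} fails, the homogeneous linear forms on $V/C_2(V)$ have both features. They need not be powers of one vector, and there may be no formula in $N$ to continue. We therefore regard $N$ as an endomorphism of a single cyclic module, and control the set of values to which it cannot be specialized.

Section 2 fixes the notation, recalls the results that we use and states the Main Theorem. Its proof occupies Section 3. Section 4 gives three consequences and works out the example of $\widehat{\mathfrak{sl}}_2$ at level $-1/2$.

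\section{Vertex operator algebras and their weak modules}\label{sec-2}

We follow the conventions of \cite{FHL, DLM1}. Let $V=\bigoplus_{n\ge0}V_n$ be a vertex operator algebra over $\C$ with vacuum $\vac$, conformal vector $\omega$ and central charge $c$. In particular, each $V_n$ is finite dimensional. We always assume that $V$ is of \emph{CFT type}, i.e.\ $V_0=\C\vac$. For $a\in V_d$ we write $\wt a=d$.

\begin{dfn}
A weak $V$-module is a vector space $W$ with operators $a_{(n)}$ $(a\in V,\ n\in\Z)$, linear in $a$, which satisfy the following conditions for all $a,b\in V$ and $w\in W$:
\begin{itemize}
\item $a_{(n)}w=0$ for all sufficiently large $n$, and $\vac_{(n)}w=\delta_{n,-1}w$;
\item for all $m,n,r\in\Z$,
\begin{align}
&\sum_{j\ge0}\binom{m}{j}(a_{(r+j)}b)_{(m+n-j)}w\notag\\
&\quad=\sum_{j\ge0}(-1)^j\binom{r}{j}\left(a_{(m+r-j)}b_{(n+j)}w-(-1)^r\,b_{(n+r-j)}a_{(m+j)}w\right). \label{jacobi}
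\end{align}
\end{itemize}
\end{dfn}

The case $r=0$ of \eqref{jacobi} is the commutator formula
\begin{equation}
[a_{(m)},b_{(n)}]=\sum_{j\ge0}\binom{m}{j}(a_{(j)}b)_{(m+n-j)}. \label{comm}
\end{equation}
The operators $L_n=\omega_{(n+1)}$ satisfy
\begin{equation}
[L_m,L_n]=(m-n)L_{m+n}+\frac{c}{12}(m^3-m)\,\delta_{m+n,0}. \label{vir}
\end{equation}
For homogeneous $a$ we put
\[\deg a_{(n)}=\wt a-n-1,\]
so that $[L_0,a_{(n)}]=(\deg a_{(n)})\,a_{(n)}$ on every weak module. A \emph{monomial} is a finite, possibly empty, product of such modes, and its degree is the sum of the degrees of the factors.

A weak module is \emph{admissible} if it has a grading $W=\bigoplus_{k\ge0}W(k)$ such that modes of degree $d$ map $W(k)$ to $W(k+d)$. It is \emph{ordinary} if $L_0$ is diagonalizable with finite dimensional eigenspaces, and the eigenvalues in each coset of $\Z$ have real parts bounded below. The algebra $V$ is \emph{rational} if all admissible modules are completely reducible.

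By a \emph{weight} of a weak module we mean an eigenvalue of $L_0$ on it. We denote
\[\Sigma(V)=\{\lambda\in\C\mid \lambda \mbox{ is a weight of some irreducible weak $V$-module}\}.\]
Modules are always counted up to isomorphism.

The graded dual $V'=\bigoplus_{n\ge0}V_n^*$ is an ordinary module \cite{FHL}. For $a\in V_d$, $b\in V$ and $\phi\in V'$ the action is given by
\begin{equation}
\langle a_{(n)}\phi,b\rangle=(-1)^d\sum_{j=0}^{d}\frac1{j!}\,\langle\phi,(L_1^ja)_{(2d-n-j-2)}b\rangle, \label{dual}
\end{equation}
and $L_0$ acts on $V_n^*$ as multiplication by $n$.

The sharpest form of our result uses an integrality condition.

\begin{dfn}\label{dfn-arith}
We call $V$ arithmetic if, for every finite linear combination $u$ of monomials of degree zero, there is a finitely generated subring $A\subset\C$ such that all eigenvalues of $u$ on $V$ are integral over $A$.
\end{dfn}

Suppose that $V$ has a homogeneous basis for which the structure constants of all products $a_{(n)}b$ lie in one finitely generated ring. After adjoining the finitely many numbers needed to express $u$ through modes of basis vectors, the matrices of $u$ on all the $V_n$ have entries in this ring. So $V$ is arithmetic. This applies to lattice vertex operator algebras, by the integral form of \cite{Bo}, and to the universal affine and Virasoro vertex operator algebras, by their Poincar\'e--Birkhoff--Witt bases. The condition passes to quotients and to subalgebras with the induced grading, since an eigenvalue on an invariant subspace or a quotient of $V_n$ is an eigenvalue on $V_n$.

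We use the following two known results.

\begin{thm}[\cite{DLM2, Li, ABD}]\label{thm-rat}
If $V$ is rational, then it has finitely many irreducible admissible modules, and all of them are ordinary. The algebra $V$ is regular if and only if it is rational and $C_2$-cofinite.
\end{thm}

\begin{thm}[\cite{ABD, Mi}]\label{thm-known}
If $V$ is $C_2$-cofinite, then it has finitely many irreducible weak modules. They are ordinary, and their weights are rational numbers.
\end{thm}

For Theorem \ref{thm-rat} see \cite[Theorem 8.1]{DLM2} and \cite[Theorem 4.5]{ABD}. Theorem \ref{thm-known} combines the finite dimensionality of the Zhu algebra with \cite[Corollary 5.7]{ABD} and \cite[Corollary 5.10]{Mi}. Our result is its converse.

\begin{thm}[Main Theorem]\label{main-thm}
For a vertex operator algebra $V$ of CFT type the following conditions are equivalent:
\begin{enumerate}
\item[(a)] $V$ is $C_2$-cofinite;
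\item[(b)] $V$ has finitely many irreducible weak modules;
\item[(c)] $V$ has fewer than $2^{\aleph_0}$ irreducible weak modules on which $L_0$ is diagonalizable;
\item[(d)] $\Sigma(V)\subset\Q$.
\end{enumerate}
If they fail, then $\C\setminus\Sigma(V)$ is at most countable. If they fail and $V$ is arithmetic, then $\Sigma(V)=\C$.
\end{thm}

\section{Proof of the Main Theorem}

By Theorem \ref{thm-known}, condition (a) implies the other three. So we assume throughout this section that $V$ is not $C_2$-cofinite. We shall construct a cyclic weak module $M$ with an endomorphism $D$ which agrees with $L_0$ on the generator. Then we show that $M/(D-\lambda)M\ne0$ for most $\lambda$, and pass to irreducible quotients.

The subspace $C_2(V)$ is graded and the $V_N$ are finite dimensional, so the set
\[I=\{N\ge0\mid V_N\not\subset C_2(V)\}\]
is infinite. For each $N\in I$ we fix a nonzero $\phi_N\in V_N^*\subset V'$ which vanishes on $C_2(V)$.

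\begin{lem}\label{lem-1}
For every $N\in I$ and every homogeneous $a\in V$ we have
\[a_{(n)}\phi_N=0\quad\mbox{for } n\ge2\wt a.\]
\end{lem}
\begin{prf}
For $a',b\in V$ and $i\ge0$,
\[a'_{(-2-i)}b=\frac1{(i+1)!}\,(L_{-1}^ia')_{(-2)}b\in C_2(V).\]
If $n\ge2d$, then every index $2d-n-j-2$ in \eqref{dual} is at most $-2$. Hence each term on the right hand side of \eqref{dual} vanishes for $\phi=\phi_N$.
\end{prf}

\vskip 1em
The bound in this lemma is the same for all $N$, which allows us to treat the $\phi_N$ as components of one vector. Let the modes act componentwise on the direct product
\[P=\prod_{N\in I}V'.\]
We put $\phi=(\phi_N)_{N\in I}\in P$, and denote by $M$ the span of all vectors $u\phi$, where $u$ is a monomial.

\begin{lem}\label{lem-2}
The space $M$ is a weak $V$-module of at most countable dimension.
\end{lem}
\begin{prf}
Let $P_0$ be the subspace of all $w\in P$ such that, for each $a\in V$, we have $a_{(m)}w=0$ for large $m$. Lemma \ref{lem-1} says that $\phi\in P_0$. The right hand side of \eqref{comm} is a finite sum, because $a_{(j)}b=0$ for large $j$. Thus \eqref{comm} holds on $P$, and for $w\in P_0$ and fixed $a,b,n$ the vector
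\[a_{(m)}b_{(n)}w=b_{(n)}a_{(m)}w+\sum_{j\ge0}\binom{m}{j}(a_{(j)}b)_{(m+n-j)}w\]
is zero for large $m$. So $P_0$ is stable under all modes, and $M\subset P_0$.

For $w\in P_0$ only finitely many terms of \eqref{jacobi} are nonzero. This identity and the vacuum axiom hold in each component, hence they hold in $P_0$. Therefore $P_0$ is a weak module and $M$ is the submodule generated by $\phi$. Finally, $V$ has a countable homogeneous basis, and $M$ is spanned by the monomials in the modes of these basis vectors, applied to $\phi$.
\end{prf}

\begin{rmk}
The fact that linear forms on $V/C_2(V)$ generate weak modules is due to Li \cite{Li}, and the last two proofs adapt his argument. Dong and Yu \cite{DY} cover such modules by $\Z$-graded ones, and $M$ is a module of this kind.
\end{rmk}

Define a linear map $D:P\to P$ by
\[D\big((w_N)_{N\in I}\big)=(N\,w_N)_{N\in I}.\]

\begin{lem}\label{lem-3}
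The map $D$ restricts to a module endomorphism of $M$, and $D\phi=L_0\phi$. Moreover, $f(D)\phi\ne0$ for every nonzero polynomial $f$.
\end{lem}
\begin{prf}
Since $D$ is a scalar on each factor of $P$, it commutes with all modes. Since $L_0\phi_N=N\phi_N$, we have $D\phi=L_0\phi$. It follows that $Du\phi=uL_0\phi\in M$ for every monomial $u$. If $f(D)\phi=0$, then $f(N)=0$ for all $N$ in the infinite set $I$, so $f=0$.
\end{prf}

\vskip 1em
Thus $(D-\lambda)M$ is a submodule for each $\lambda\in\C$. It is proper exactly when $\lambda$ lies outside the set
\[S=\{\lambda\in\C\mid \phi\in(D-\lambda)M\}.\]

\begin{lem}\label{lem-4}
The set $S$ is at most countable.
\end{lem}
\begin{prf}
For each $\lambda\in S$ choose $\psi_\lambda\in M$ with $(D-\lambda)\psi_\lambda=\phi$. By Lemma \ref{lem-2} it is enough to show that these vectors are linearly independent. Suppose that $\sum_{i=1}^r c_i\,\psi_{\lambda_i}=0$ with distinct $\lambda_1,\dots,\lambda_r$. Applying $\prod_{j}(D-\lambda_j)$ gives $f(D)\phi=0$, where
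\[f(x)=\sum_{i=1}^r c_i\prod_{j\ne i}(x-\lambda_j).\]
By Lemma \ref{lem-3} we have $f=0$, and evaluation at $x=\lambda_i$ gives $c_i=0$.
\end{prf}

\begin{rmk}
This use of the linear independence of resolvents goes back to Amitsur \cite{Am}.
\end{rmk}

\begin{lem}\label{lem-5}
If $V$ is arithmetic, then $S$ has at most one element.
\end{lem}

We first turn membership in $S$ into a statement about units.

\begin{lem}\label{lem-6}
Let $V$ be arithmetic and $\lambda\in S$. Then there is a finitely generated subring $A_\lambda\subset\C$ in which $N-\lambda$ is a unit for every $N\in I$.
\end{lem}
\begin{prf}
Write $\phi=(D-\lambda)u\phi$, where $u=\sum_k u_k$ is a finite sum and $u_k$ is a linear combination of monomials of degree $k$. In the factor of $P$ with index $N$ this equation reads
\[\phi_N=(N-\lambda)\sum_k u_k\phi_N.\]
Since $u_k\phi_N\in V_{N+k}^*$, comparison of the components of weight $N$ gives
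\[\phi_N=(N-\lambda)\,u_0\phi_N.\]
So $N\ne\lambda$, and $(N-\lambda)^{-1}$ is an eigenvalue of $u_0$ on $V_N^*$.

By \eqref{dual}, a mode of degree $k$ on $V'$ is the transpose of a finite linear combination of modes of degree $-k$ on $V$. Hence $u_0$ is the transpose of a finite linear combination $v$ of monomials of degree zero, and $v$ does not depend on $N$. As $V_N$ is finite dimensional, $(N-\lambda)^{-1}$ is an eigenvalue of $v$ on $V_N$.

Let $A$ be a ring given by Definition \ref{dfn-arith} for $v$, and put $A_\lambda=A[\lambda]$. The number $x=N-\lambda$ belongs to $A_\lambda$ and satisfies an equation
\[x^{-r}+b_1x^{-r+1}+\dots+b_r=0,\qquad b_i\in A.\]
Multiplying by $x^{r-1}$ shows that $x^{-1}\in A_\lambda$.
\end{prf}

\begin{prfn}{Lemma \ref{lem-5}}
We use Lang's theorem on the unit equation \cite{La}: if $B$ is a finitely generated subring of $\C$, then $x+y=1$ has only finitely many solutions in units $x,y$ of $B$.

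Suppose that $\lambda\ne\mu$ both belong to $S$. Let $B$ be the ring generated by $A_\lambda$, $A_\mu$ and $(\mu-\lambda)^{-1}$. By Lemma \ref{lem-6}, for every $N\in I$ the numbers
\[x_N=\frac{N-\lambda}{\mu-\lambda},\qquad y_N=\frac{\mu-N}{\mu-\lambda}\]
are units of $B$, and $x_N+y_N=1$. These solutions are distinct and $I$ is infinite, which contradicts Lang's theorem.
\end{prfn}

\vskip 1em
We can now finish the proof of Theorem \ref{main-thm}. Let $\lambda\in\C\setminus S$. By Zorn's lemma there is a submodule $K_\lambda\subset M$ which is maximal among those that contain $(D-\lambda)M$ and do not contain $\phi$. Any larger submodule contains $\phi$, and is therefore equal to $M$. So
\[W_\lambda=M/K_\lambda\]
is an irreducible weak module. By Lemmas \ref{lem-1} and \ref{lem-3}, the image $w_\lambda\ne0$ of $\phi$ satisfies
\begin{equation}
L_0w_\lambda=\lambda\,w_\lambda,\qquad a_{(n)}w_\lambda=0\quad(n\ge2\wt a). \label{w}
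\end{equation}
Thus $\C\setminus\Sigma(V)\subset S$. This set is at most countable by Lemma \ref{lem-4}, and (d) fails.

The module $W_\lambda$ is spanned by monomials applied to $w_\lambda$. Hence $L_0$ is diagonalizable on it, with all weights in $\lambda+\Z$. In particular, $W_\lambda$ and $W_\mu$ are not isomorphic if $\lambda-\mu\notin\Z$. Since $\C\setminus S$ meets $2^{\aleph_0}$ cosets of $\Z$, conditions (c) and (b) fail as well.

Finally, let $V$ be arithmetic and let $\mu\in\C$. The polynomial
\[g(k)=2k(\mu-k)+\frac{c}{12}(k^3-k)\]
is nonzero, because its coefficient of $k^2$ is $-2$. By Lemma \ref{lem-5} we can choose an integer $k\ge3$ such that $g(k)\ne0$ and $\lambda=\mu-k\notin S$. We have $L_kw_\lambda=\omega_{(k+1)}w_\lambda=0$ by \eqref{w}, and then \eqref{vir} gives
\[L_kL_{-k}w_\lambda=g(k)\,w_\lambda\ne0.\]
So $L_{-k}w_\lambda$ is a nonzero vector of weight $\mu$ in $W_\lambda$. This shows that $\Sigma(V)=\C$, and completes the proof.

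\section{Applications of the Main Theorem}

An equivalence of categories preserves the number of simple objects. So condition (b) shows that $C_2$-cofiniteness depends only on the category of weak modules, with no reference to its tensor product or to $L_0$.

\begin{cor}
Let $V$ and $\tilde V$ be of CFT type, with equivalent categories of weak modules. Then $V$ is $C_2$-cofinite if and only if $\tilde V$ is.
\end{cor}

Condition (d) can be checked on one module at a time. For an irreducible weak module $W$, let $J_W$ be the ideal of all $a\in V$ whose modes act as zero on $W$.

\begin{cor}
The algebra $V$ is $C_2$-cofinite if and only if $V/J_W$ is $C_2$-cofinite for every irreducible weak module $W$.
\end{cor}
\begin{prf}
Quotients of $C_2$-cofinite algebras are $C_2$-cofinite. Conversely, $J_W$ is a proper graded ideal, so $V/J_W$ is of CFT type, and $W$ is an irreducible weak module over it. If $V/J_W$ is $C_2$-cofinite, the weights of $W$ are rational by Theorem \ref{thm-known}. If this holds for all $W$, then $\Sigma(V)\subset\Q$.
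\end{prf}

\vskip 1em
No bound on the number of the ideals $J_W$, or on the codimensions of the spaces $C_2(V/J_W)$, is required here. The third consequence concerns Zhu's conjecture.

\begin{cor}\label{cor-rational}
Let $V$ be rational and of CFT type. Then exactly one of the following statements holds:
\begin{itemize}
\item $V$ is $C_2$-cofinite and regular;
\item for all $\lambda\in\C$ outside a countable set, $V$ has an irreducible weak module on which $L_0$ is diagonalizable, whose weights lie in $\lambda+\Z$ and have real parts unbounded below.
\end{itemize}
Moreover, $V$ is regular if and only if every irreducible weak module is admissible.
\end{cor}
\begin{prf}
If $V$ is $C_2$-cofinite, then it is regular by Theorem \ref{thm-rat}. Its irreducible weak modules are then ordinary, hence admissible, and the second statement is false.

Suppose that $V$ is not $C_2$-cofinite. By Theorem \ref{thm-rat} it is not regular, and the weights of its irreducible admissible modules lie in finitely many cosets of $\Z$. For $\lambda$ outside these cosets and outside $S$, the module $W_\lambda$ is not admissible. If the real parts of its weights were bounded below, the eigenspaces of $L_0$ would make it admissible. So they are unbounded below.
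\end{prf}

\vskip 1em
We close with an example which shows the role of the weak modules. Let $V$ be the simple affine vertex operator algebra of $\mathfrak{sl}_2$ at level $-1/2$. It is the even part of the vertex algebra generated by two fields $\beta,\gamma$ of weight $1/2$ \cite{FF}. Their modes act on $\C[x_r,y_r\mid r=\frac12,\frac32,\dots]$ by
\[\beta_{-r}=x_r,\quad \gamma_r=\frac{\p}{\p x_r},\quad \gamma_{-r}=y_r,\quad \beta_r=-\frac{\p}{\p y_r},\]
and
\[L_0=\sum_{r>0}r\left(x_r\frac{\p}{\p x_r}+y_r\frac{\p}{\p y_r}\right).\]

By \cite{AM}, the Zhu algebra of $V$ is a quotient of $U(\mathfrak{sl}_2)$ whose irreducible highest weight modules have the highest weights
\[j=0,\quad 1,\quad -\tfrac12,\quad -\tfrac32.\]
Every primitive ideal of $U(\mathfrak{sl}_2)$ is the annihilator of an irreducible highest weight module. So the lowest weight of an irreducible admissible $V$-module is one of the numbers
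\[\frac{j(j+2)}{6}=0,\quad \frac12,\quad -\frac18.\]
Only $j=0$ and $j=1$ give ordinary modules.

On the other hand, for any $\lambda\in\C$ the same operators make
\[x_{1/2}^{2\lambda}\,\C[x_{1/2},x_{1/2}^{-1},x_{3/2},x_{5/2},\dots;\ y_{1/2},y_{3/2},\dots]\]
a weak $V$-module, in which $x_{1/2}^{2\lambda}$ has weight $\lambda$. Modules of this type are known as spectral flows of relaxed highest weight modules, see \cite{Ri}. An irreducible quotient of the submodule generated by $x_{1/2}^{2\lambda}$ shows that $\lambda\in\Sigma(V)$. Thus $\Sigma(V)=\C$, and $V$ is not $C_2$-cofinite.

This algebra has just two irreducible ordinary modules, and all its irreducible admissible modules have rational weights. Hence in Theorem \ref{main-thm} one cannot replace weak modules by ordinary modules in (b), nor by admissible modules in (d).

\end{document}
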